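\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\vcdim}{VC-dim}
\newcommand{\R}{\mathbb R}
\newcommand{\uX}{\underline{X}}
\newcommand{\oX}{\overline{X}}

\begin{document}

\title[Ample classes without optimal unlabeled compression]{Ample classes
without optimal unlabeled sample compression schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Maximum classes of VC-dimension $d$ have unlabeled sample compression
schemes of size $d$, and the more general ample classes have labeled
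schemes of size $d$. Moran and Warmuth, and later Chalopin, Chepoi, Moran,
and Warmuth, asked whether ample classes also have unlabeled schemes of
size $d$. We show that they need not. For every $d\ge 113$ we construct an
ample class of VC-dimension $d$ with no unlabeled scheme of size $d$, even
if the reconstructor may leave the class. In particular, this class has no
representation map.

If the reconstructor must stay in the class, the failure is total: we
construct ample classes with no proper unlabeled scheme of any size. As a
geometric consequence, we obtain a simplicial ball that is not
partitionable, answering a question of Duval, Goeckner, Klivans, and Martin.
\end{abstract}

\maketitle

\section{Introduction}

By the Sandwich Lemma, the size of a finite concept class $C$ lies between
the number of sets that support a cube of $C$ and the number of sets
shattered by $C$. The classes for which the two bounds meet are called
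\emph{ample}, \emph{lopsided}, or \emph{extremal}~\cite{La,BR,BCDK}. They
include the \emph{maximum} classes, which attain the Sauer--Shelah--Perles
bound, and the classes of sign patterns of convex sets.

These families are a testing ground for the conjecture of Floyd and
Warmuth~\cite{FW} that every class of VC-dimension $d$ has a sample
compression scheme of size $O(d)$. For arbitrary classes, the exponential
bound of Moran and Yehudayoff~\cite{MY} was recently lowered to
$O(d^2\log^2 d)$ by Cai et al.~\cite{Cai}, and Chernikov~\cite{Ch} obtained
proper schemes of size $2^{O(d)}$. All these schemes transmit labels. For
maximum and ample classes, the size $d$ itself can be reached. Moran and
Warmuth~\cite{MW} gave proper labeled schemes of size $d$ for ample classes.
Chalopin, Chepoi, Moran, and Warmuth~\cite{CCMW} gave proper \emph{unlabeled}
schemes of size $d$ for maximum classes, by constructing the
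\emph{representation maps} introduced by Kuzmin and Warmuth~\cite{KW}. Both
\cite{MW} and \cite{CCMW} leave open whether ample classes have unlabeled
schemes of size $d$.

\subsection{Main Results}

\subsubsection{Unlabeled Compression of Size $d$.}
Theorem~\ref{thm:size} answers this question negatively: \emph{for every
$d\ge113$, some ample class of VC-dimension $d$ has no unlabeled sample
compression scheme of size $d$, proper or not.} So the construction of
representation maps in~\cite[Theorem~5.1]{CCMW} cannot be extended from
maximum classes to ample classes.

\subsubsection{Proper Unlabeled Compression.}
The schemes considered in~\cite{CCMW} are proper. For such schemes, allowing
a larger size does not help. Theorem~\ref{thm:proper} provides $\epsilon>0$
and, for infinitely many $n$, \emph{an ample class on $n$ points for which
every unlabeled scheme, of any size, outputs some hypothesis at Hamming
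distance at least $\epsilon n$ from the class.}

\subsubsection{Partitionings of Balls.}
The realizable samples of an ample class other than a full cube form a
simplicial ball, and representation maps are the partitionings of this ball.
We deduce in Theorem~\ref{thm:ball} that \emph{some simplicial ball is not
partitionable}. This answers~\cite[Question~4.1]{DGKM}.

\subsubsection{Relation to Previous Works.}
\begin{itemize}
\item Using a construction of Hall~\cite{Hall}, the authors of~\cite{CCMW}
found a maximum class without corners. They identified representation maps
with unique sink orientations, and corner peelings with the acyclic ones.
Their class thus has no \emph{acyclic} unique sink orientation. Ours have no
unique sink orientation at all.
\item P\'alv\"olgyi and Tardos~\cite{PT} found a class of VC-dimension $2$
with no unlabeled scheme of size $2$. Their class is not ample.
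\item Ample classes are special complexes of oriented matroids. These
complexes have proper labeled schemes of size $d$~\cite{CKP}.
Marc~\cite{Marc} constructed proper unlabeled schemes of size $d$ for
oriented matroids and left the case of their complexes open. Our results
settle that case negatively.
\item Duval, Goeckner, Klivans, and Martin~\cite{DGKM} found the first
non-partitionable Cohen--Macaulay complex, and Juhnke-Kubitzke and
Venturello~\cite{JV} found a balanced one. We borrow the strategy
of~\cite{DGKM}: find an obstruction for a nested pair, then use many copies
and the pigeonhole principle. They glue their copies along a subcomplex,
whereas we take a product. Our obstruction is assembled from realizable
pieces that are incompatible around cycles, in the spirit of the
non-Euclidean oriented matroid programs of Edmonds, Fukuda, and Mandel
(see~\cite[Chapter~10]{OM}).
\end{itemize}

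\subsubsection{What Remains Open.}
For improper schemes we prove the lower bound $d+1$ and nothing larger. We do
not know whether ample classes always have improper unlabeled schemes of size
$O(d)$, and our results do not affect the conjecture of Floyd and Warmuth.
The least dimension of an ample class without a representation map lies
between $3$ (by~\cite{CCMW}) and $113$.

\subsection{Organization}
Section~\ref{s:prel} contains the definitions and the results that we quote.
Section~\ref{s:tools} describes three ways of building ample classes.
Section~\ref{s:chain} constructs a chain of ample classes on $100$ points,
on which everything else rests. Sections~\ref{s:size}, \ref{s:proper},
and~\ref{s:ball} prove the three main results.

\section{Preliminaries}\label{s:prel}

A \emph{concept class} is a family $C\subseteq 2^U$, where $U$ is finite. We
identify a concept with its characteristic function, whose values are its
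\emph{labels}. A class on a subset of $U$ is also regarded as a class on $U$,
with label $0$ on the other points. The restriction of $C$ to $Y$ is
$C|Y=\{c\cap Y:c\in C\}$. Two concepts \emph{disagree on} $Y$ if their labels
differ at some point of $Y$. A \emph{$Y$-cube} is a class of the form
$\{c\cup T:T\subseteq Y\}$ with $c\cap Y=\varnothing$.

Let $\oX(C)$ consist of the sets $Y$ \emph{shattered} by $C$, i.e., with
$C|Y=2^Y$. The largest size of such a set is $\vcdim(C)$. Let $\uX(C)$
consist of the sets $Y$ such that $C$ contains a $Y$-cube. The Sandwich Lemma
states that $|\uX(C)|\le|C|\le|\oX(C)|$. If either inequality is an equality,
then so is the other~\cite{BR,BCDK}. In this case $C$ is \emph{ample}, and we
write $X(C)$ for $\uX(C)=\oX(C)$. Restrictions of ample classes, their
intersections with cubes, and their reductions
$C^x=\{c\in C: x\notin c,\ c\cup\{x\}\in C\}$ are ample. Thus, if $C$ is
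ample and shatters all proper subsets of $Y$ but not $Y$, then $C|Y$ misses
exactly one labeling of $Y$.

A \emph{realizable sample} of $C$ is a function $s=c|Y$ with $c\in C$ and
domain $\dom(s)=Y$. An \emph{unlabeled sample compression scheme} of size $k$
assigns to each realizable sample $s$ a set $\alpha(s)\subseteq\dom(s)$ of
size at most $k$, and to each set $T$ in the image of $\alpha$ a hypothesis
$\beta(T)\in2^U$, so that $\beta(\alpha(s))|\dom(s)=s$. The map $\beta$ is the
\emph{reconstructor}. The scheme is \emph{proper} if $\beta$ takes its values
in $C$.

We call a map $\rho$ from sets to concepts \emph{non-clashing} if $\rho(T)$
and $\rho(T')$ disagree on $T\Delta T'$ whenever $T\ne T'$. The next theorem
extends results of Szab\'o and Welzl~\cite{SW} on cubes.

\begin{theorem}[{\cite[Theorem~6.1 and Corollary~6.7]{CCMW}}]\label{thm:rep}
For an ample class $C$ and a bijection $r:C\to X(C)$, the following
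conditions are equivalent:
\begin{enumerate}[(1)]
\item every realizable sample $s$ is consistent with exactly one $c\in C$
such that $r(c)\subseteq\dom(s)$;
\item $r^{-1}$ is non-clashing.
\end{enumerate}
If they hold, then $r$ is called a \emph{representation map}. In this case
each $c\in C$ lies in an $r(c)$-cube contained in $C$, and $r^{-1}$ is the
reconstructor of a proper unlabeled scheme of size $\vcdim(C)$.
\end{theorem}

The next lemma is all that we use about an arbitrary scheme.

\begin{lemma}\label{lem:scheme}
Let $\beta$ be the reconstructor of an unlabeled scheme of size $k$ for $C$.
\begin{enumerate}[(i)]
\item If $Y$ is shattered by $C$, then $\beta$ is defined and non-clashing on
$2^Y$.
\item If $|Y|=k+1$ and $C|Y=2^Y\setminus\{g\}$, then $\beta(T)$ and $g$
disagree on $Y\setminus T$ for every $T\subsetneq Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Y'$ is shattered, then the $2^{|Y'|}$ samples with domain $Y'$ are
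compressed to distinct subsets of $Y'$. Hence $\beta$ is defined on $2^{Y'}$,
and $T\mapsto\beta(T)|Y'$ is a bijection of $2^{Y'}$. In case (ii), the same
count shows that $T\mapsto\beta(T)|Y$ maps the proper subsets of $Y$
bijectively onto $C|Y$.

Set $\rho(T)=\beta(T)|Y$ for $T\subseteq Y$, except that $\rho(Y)=g$ in case
(ii). In both cases $T\mapsto\rho(T)|Y'$ is a bijection of $2^{Y'}$ for every
$Y'\subseteq Y$. So $\rho^{-1}$ satisfies Theorem~\ref{thm:rep}(1) for the
class $2^Y$, and $\rho$ is non-clashing. This gives (i), and the pair $T,Y$
gives (ii).
\end{proof}

\section{Constructions of Ample Classes}\label{s:tools}

\subsection{Realizable Classes}
Let $\Omega$ be an open convex subset of a real affine space $V$, and let
$(x_u)_{u\in S}$ be affine functions on $V$, none of them identically zero.
Each $p\in\Omega$ at which no $x_u$ vanishes defines the concept
$\{u:x_u(p)<0\}$. By a theorem of Lawrence~\cite{La}, these concepts form an
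ample class $C(\Omega)$. A set $Y\subseteq S$ is \emph{independent} on $V$ if
the linear parts of the $x_u$, $u\in Y$, are linearly independent.

\begin{lemma}\label{lem:real}
\begin{enumerate}[(i)]
\item If $\sum_u\lambda_ux_u$ is a nonnegative constant and $\lambda\neq0$,
then no concept of $C(\Omega)$ has label $1$ wherever $\lambda_u>0$ and label
$0$ wherever $\lambda_u<0$. In particular, $\vcdim(C(\Omega))\le\dim V$.
\item If $Y$ is independent and its functions vanish at $p\in\Omega$, then
every labeling of $Y$ is realized by a concept of $C(\Omega)$ that has label
$1$ wherever $x_u(p)<0$ and label $0$ wherever $x_u(p)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A point defining the concept excluded in (i) would make the sum negative, and
any $\dim V+1$ functions satisfy such a relation. For (ii), move $p$ slightly
in a suitable generic direction.
\end{proof}

\subsection{Unions}

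\begin{lemma}\label{lem:union}
Let $C_1,\dots,C_m$ be ample classes on $U$ such that
$|\bigcap_{j\in J}C_j|=|\bigcap_{j\in J}X(C_j)|$ whenever $|J|\ge2$. Then
$C=\bigcup_jC_j$ is ample and $X(C)=\bigcup_jX(C_j)$. The hypothesis holds in
particular if $C_i\cap C_j=X(C_i)\cap X(C_j)$ for all $i\neq j$.
\end{lemma}

\begin{proof}
Inclusion--exclusion and the Sandwich Lemma give
$|C|=|\bigcup_jX(C_j)|\le|\uX(C)|\le|C|$.
\end{proof}

\subsection{Graded Products}
A \emph{grading} on $U$ is a map $F:2^U\to\{0,1,2,\dots,\infty\}$ such that
the class $\{F\le j\}$ is ample or empty for each finite $j$. Its
\emph{shattering function} is $f(S)=\min\{j: \{F\le j\}\text{ shatters }S\}$,
where $\min\varnothing=\infty$. For instance, $F(c)=|c|$ is a grading with
$f(S)=|S|$.

\begin{lemma}\label{lem:product}
Let $F_1,\dots,F_N$ be gradings on disjoint sets $U_1,\dots,U_N$, with
shattering functions $f_1,\dots,f_N$, and let $t\in\R$. Then
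$W=\{c:\sum_kF_k(c\cap U_k)\le t\}$ is ample, and
$X(W)=\{S:\sum_kf_k(S\cap U_k)\le t\}$.
\end{lemma}

\begin{proof}
Let $X'$ be the last family. By ampleness, $F_k$ and $f_k$ take each finite
value equally often, so $|X'|=|W|$. If $S\in X'$, then
$\{F_k\le f_k(S\cap U_k)\}$ contains an $(S\cap U_k)$-cube for each $k$, and
the product of these cubes lies in $W$. Hence
$|W|=|X'|\le|\uX(W)|\le|W|$.
\end{proof}

\section{A Chain of Ample Classes}\label{s:chain}

\subsection{The Domain and the Chain}
Start from the complete graph on four vertices. Each vertex $u$ has a
\emph{port} $P_u$ consisting of four points: a point $v_u$, and a point
$w_{u,e}$ for each edge $e$ at $u$. Each edge $e=uu'$ has a \emph{bridge}
consisting of $22$ points, which we name locally
$1,\dots,10,z_1,z_1',\dots,z_6,z_6'$. Eight of them are the points of the two
ports:
\[
1=w_{u,e},\quad 2=v_u,\quad \{1,2,3,4\}=P_u,\qquad
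10=w_{u',e},\quad 9=v_{u'},\quad \{7,8,9,10\}=P_{u'}.
\]
The other $14$ points belong to no other bridge. We also write $y_{u,e}=5$
and $y_{u',e}=6$. From now on, $U$ is the union of the bridges, so
$|U|=16+6\cdot14=100$.

In each bridge, set
\[
\sigma_i=\{i+1,i+2,i+3,i+4\}\quad(0\le i\le6),\qquad
K_i=\{i+1,i+2,i+3\}\quad(1\le i\le6).
\]
Thus $\sigma_{i-1}=K_i\cup\{i\}$ and $\sigma_i=K_i\cup\{i+4\}$, and
$\sigma_0,\sigma_6$ are the two ports. The $36$ sets $K_i$ are the
\emph{nodes}, and $z_i,z_i'$ are the \emph{proxies} of $K_i$. Put
\[
(a_1,\dots,a_6)=(0,1,1,1,1,1),\qquad (b_1,\dots,b_6)=(1,1,1,1,1,0).
\]
A \emph{circuit} is a set of six points of one of the following types:
\begin{enumerate}[(a)]
\item $\sigma_i\cup\{i,i+5\}$, where $1\le i\le5$;
\item $P_u\cup\{y_{u,e},y_{u,e'}\}$, where $e\ne e'$ are edges at $u$;
\item $K_i\cup\{y,z_i,z_i'\}$, where $1\le i\le 6$ and $y\in\{i,i+4\}$.
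\end{enumerate}
The \emph{core} of a circuit is $\sigma_i$, $P_u$, or $K_i$, respectively.

\begin{proposition}\label{prop:chain}
There are ample classes
$\varnothing\in A_2\subseteq A_3\subseteq A_4\subseteq A_5\subseteq A_6
\subseteq2^U$ with $\vcdim(A_j)\le j$ and the following properties.
\begin{enumerate}[(i)]
\item If $S$ is a node, a node together with one of its proxies, or a
circuit, then $S\in X(A_{|S|})$ and all proper subsets of $S$ belong to
$X(A_{|S|-1})$.
\item Every labeling of a node $K_i$ is realized by a concept of $A_3$ with
labels $a_i,b_i,1,1$ at $i,i+4,z_i,z_i'$.
\item For a circuit $\pi$, let $g_\pi$ be the unique labeling of $\pi$ missing
from $A_5|\pi$. According to the type of $\pi$:
\begin{enumerate}[(a)]
\item $g_\pi(i)=a_i$ and $g_\pi(i+5)=b_{i+1}$;
\item $g_\pi(y_{u,e})=g_\pi(y_{u,e'})=1$;
\item $g_\pi(z_i)=g_\pi(z_i')=1$, and $g_\pi(y)$ is $1-a_i$ if $y=i$ and
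$1-b_i$ if $y=i+4$.
\end{enumerate}
\end{enumerate}
\end{proposition}

We first derive the obstruction, and prove the proposition in
Sections~\ref{s:bridge} and~\ref{s:glue}.

\subsection{The Obstruction}
Let $\rho$ assign a concept in $2^U$ to each of the sets $K_i$ and $\sigma_i$
of each bridge. Call a node $K_i$ \emph{good} if $\rho(K_i)$ has the labels
$a_i,b_i$ at $i,i+4$, and \emph{bad} otherwise.

\begin{lemma}\label{lem:obs}
Suppose that
\begin{enumerate}[{(O}1)]
\item $\rho$ is non-clashing on each triple $\{K_i,\sigma_{i-1},\sigma_i\}$;
\item for each circuit $\pi$ of type (a) or (b), with core $\sigma$, the
concept $\rho(\sigma)$ disagrees with $g_\pi$ on $\pi\setminus\sigma$.
\end{enumerate}
Then at least two nodes are bad.
\end{lemma}

\begin{proof}
Consider a bridge whose six nodes are good. By (O1),
$\rho(\sigma_{i-1})(i)\neq a_i$ and $\rho(\sigma_i)(i+4)\ne b_i$. Moreover,
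$\rho(\sigma_{i-1})$ and $\rho(\sigma_i)$ disagree on $\{i,i+4\}$. Hence
\[
\rho(\sigma_{i-1})(i+4)\ne b_i\ \Longrightarrow\ \rho(\sigma_i)(i)=a_i
\qquad(1\le i\le6).
\]
By (O2) for the circuits of type (a),
\[
\rho(\sigma_i)(i)=a_i\ \Longrightarrow\ \rho(\sigma_i)(i+5)\ne b_{i+1}
\qquad(1\le i\le5).
\]
Since $b_1=a_6=1$, these implications together show that
$\rho(\sigma_0)(5)=0$ implies $\rho(\sigma_6)(6)=1$. In other words, the edge
$e$ of this bridge has an end $u$ with $\rho(P_u)(y_{u,e})=1$.

If at most one node is bad, then this applies to five edges. There are only
four vertices, so $\rho(P_u)(y_{u,e})=\rho(P_u)(y_{u,e'})=1$ for some $u$ and
some $e\ne e'$. This contradicts (O2) for a circuit of type (b).
\end{proof}

\begin{corollary}\label{cor:pair}
No representation map of $A_5$ maps $A_3$ onto $X(A_3)$.
\end{corollary}

\begin{proof}
Let $\rho$ be the inverse of such a map $r$. It satisfies (O1). By
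Theorem~\ref{thm:rep}, $\rho(\sigma)$ lies in a $\sigma$-cube of $A_5$. No
concept of this cube realizes $g_\pi$, which gives (O2). The restriction of
$r$ to $A_3$ is a representation map, so $\rho(K_i)$ lies in a $K_i$-cube of
$A_3$. As $A_3$ shatters no set of size four,
Proposition~\ref{prop:chain}(ii) forces this cube to have the labels
$a_i,b_i$ at $i,i+4$. So all nodes are good, contrary to Lemma~\ref{lem:obs}.
\end{proof}

\subsection{The Classes on a Bridge}\label{s:bridge}
We construct affine spaces $V_2\subset\dots\subset V_6$ with $\dim V_j=j$,
and one affine function for each point of a bridge.

\subsubsection{The Flats.}
Consider the following linear forms on $\R^{10}$:
\begin{align*}
\phi_0&=x_1-x_2, & \phi_6&=x_{10}-x_9,\\
\phi_1&=-3x_2+14x_3+x_4-x_5, & \phi_5&=-3x_9+14x_8+x_7-x_6,\\
\phi_2&=-x_3-2x_4+4x_5-2x_6, & \phi_4&=-x_8-2x_7+4x_6-2x_5,\\
\phi_3&=-x_4+x_5+x_6-x_7.
\end{align*}
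The \emph{mirror} $x_j\leftrightarrow x_{11-j}$ exchanges $\phi_i$ and
$\phi_{6-i}$. The form $\phi_i$ involves only the variables in $\sigma_i$.
For $1\le i\le6$, the coefficient of $x_i$ in $\phi_{i-1}$ is negative if
$a_i=1$ and positive if $a_i=0$. The same holds for the coefficient of
$x_{i+4}$ in $\phi_i$ and $b_i$.

Write $\Phi=(\phi_0,\dots,\phi_6)$ and
$\gamma=(\gamma_0,\dots,\gamma_6)=(12,20,26,30,26,20,12)$, and set
\[
V_3=\{x:\Phi(x)=\gamma\},\qquad
V_5=\{x:\gamma-\Phi(x)\text{ is an arithmetic progression}\}.
\]
The three variables in $K_i$ and the value of $\Phi$ can be prescribed
freely, and they determine the other variables one after another. Hence the
variables in $K_i$ are affine coordinates on $V_3$. Together with
$\phi_{i-1},\phi_i$, or equivalently with $x_i,x_{i+4}$, they are affine
coordinates on $V_5$. Let $p_i$ be the point of $V_3$ that vanishes on $K_i$.
Since $\gamma$ is positive, the signs of $p_i$ at $i$ and $i+4$ give the
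labels $a_i$ and $b_i$. Since $\gamma$ is strictly concave, we have on $V_5$
\begin{equation}\label{eq:a}
2\phi_i-\phi_{i-1}-\phi_{i+1}=2\gamma_i-\gamma_{i-1}-\gamma_{i+1}>0
\qquad(1\le i\le5).
\end{equation}
The identity $\phi_1+\phi_5+14(\phi_2+\phi_4)-27\phi_3=-3(x_2+x_9)$ shows that
$x_2+x_9=14$ on $V_3$. Put $V_2=\{x\in V_3:x_2=7\}$. On $V_2$, the functions
$x_1,x_2,x_9,x_{10}$ are the constants $19,7,7,19$.

The following six points and their mirror images are the \emph{anchors}.
\[
\begin{array}{c|c|rrrrrrrrrr}
&\text{flat}&x_1&x_2&x_3&x_4&x_5&x_6&x_7&x_8&x_9&x_{10}\\\hline
q_1&V_5&0&0&0&0&0&1&7&8&50&2\\
q_2&V_3&0&-12&0&0&16&19&5&8&26&38\\
q_3&V_3&12&0&0&104&84&51&1&8&14&26\\
q_4&V_3&12&0&4&0&36&57&63&4&14&26\\
q_5&V_2&19&7&0&167&126&72&1&8&7&19\\
q_6&V_2&19&7&6&0&43&70&83&2&7&19
\end{array}
\]
Substitution gives $\Phi(q_2)=\dots=\Phi(q_6)=\gamma$ and
$\gamma-\Phi(q_1)=(12,20,28,36,44,52,60)$, so each anchor lies in the stated
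flat. The variables vanishing at an anchor are independent on that flat.
Indeed, $x_1,\dots,x_5$ are coordinates on $V_5$, while $x_2,x_3,x_4$ are
coordinates on $V_3$, where $x_1=x_2+12$.

\subsubsection{The Proxies.}
Let $\xi_i=\phi_i/\gamma_i-1$, a function that vanishes on $V_3$. Let
$\ell_i=\sum_{j\in K_i}x_j$ for $2\le i\le5$, and let
$\ell_1=10(x_3+x_4)-x_2$ and $\ell_6=10(x_7+x_8)-x_9$. For constants
$0<\eta<1/2$ and $R>0$, define
\[
x_{z_i}=\xi_i-2\xi_{i-1}-\eta+R\ell_i,\qquad
x_{z_i'}=\xi_{i-1}-2\xi_i-\eta+R\ell_i .
\]
Both functions are negative at $p_i$. The set $K_i\cup\{z_i,z_i'\}$ is
independent on $V_5$, and
\begin{equation}\label{eq:c}
3\phi_{i-1}/\gamma_{i-1}+2x_{z_i}+x_{z_i'}-3R\ell_i
=3\phi_i/\gamma_i+x_{z_i}+2x_{z_i'}-3R\ell_i=3-3\eta>0 .
\end{equation}

Let $\Omega=\{x_1>x_2,\ x_{10}>x_9\}$, an open convex set containing $V_3$.
Choose a flat $V_3\subset V_4\subset V_5$ on which none of the twelve
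functions $\xi_i-2\xi_{i-1}$ and $\xi_{i-1}-2\xi_i$ is constant; this excludes
finitely many flats. The points of $V_4$ vanishing on $K_i$ form a line that
crosses $V_3$ at $p_i$. On this line each proxy of $K_i$ is nonconstant and
does not depend on $R$, and its zero tends to $p_i$ as $\eta\to0$. Fix $\eta$
so small that all these zeros lie in $\Omega$.

The table shows that each $\ell_i$ is positive at each anchor, except that
$\ell_1,\ell_2$ vanish at $q_1$ and $\ell_5,\ell_6$ vanish at its mirror
image. At $q_1$ we have $\xi_0=\xi_1=-1$ and $\xi_2=-14/13$, so the proxies of
$K_1$ and $K_2$ are at least $12/13-\eta>0$ there. The mirror case is the
same. We can therefore fix $R$ so large that all proxies are positive at all
anchors.

\subsubsection{General Position.}
Let $V_6=V_5\times\R$, and extend all functions to $V_6$ by projection. Keep
the flats and the functions indexed by $E=\{1,2,9,10\}$ fixed, so that
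$\Omega$ is fixed too. Perturb the other $18$ functions generically. Then a
set $Y$ of at most $j$ points is independent on $V_j$ as soon as $Y\cap E$ is.

A small perturbation preserves the facts recorded above, in the following
sense. A common zero of independent functions moves continuously, so it stays
in $\Omega$ if it was there, and the strict signs of the other functions at it
persist. A circuit of type (a) or (c) contains an independent set of size
five on $V_5$. Its affine relation \eqref{eq:a} or \eqref{eq:c} is therefore
unique up to scaling and moves continuously, so the constant stays positive
and the nonzero coefficients keep their signs.

Define $G_4=C(V_4\cap\Omega)$, and $G_j=C(V_j)$ for $j=2,3,5,6$. These are
nested ample classes with $\vcdim(G_j)\le j$. Lemma~\ref{lem:real}(ii) applied
to the anchors, together with the definitions of $\Omega$ and $V_2$, gives the
following facts and their mirror images.
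\begin{enumerate}[{(B}1)]
\item $G_5$ contains all subsets of $\{1,2,3,4,5\}$.
\item $G_3$ contains all subsets of $\{1,2,3,4\}$ that contain $2$, and all
subsets of $\{2,3\}$ and of $\{2,4\}$. No concept of $G_4$ contains $1$
without containing $2$.
\item $G_2$ contains $\varnothing$, $\{3\}$, and $\{4\}$. No concept of $G_2$
meets $E$.
\end{enumerate}

\subsection{Gluing the Bridges}\label{s:glue}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Let $G_j^e$ be the copy of $G_j$ on the bridge of $e$. For a vertex $u$, let
$B_2^u$ consist of all subsets of the three pairs $\{v_u,w_{u,e}\}$. For
$j=5,6$, let $B_j^u$ consist of all subsets of size at most $j$ of the
seven-point set $P_u\cup\{y_{u,e}:e\ni u\}$. The classes $B^u_j$ are closed
under taking subsets, so they are ample with $X(B_j^u)=B_j^u$. Define
\[
A_j=\bigcup_eG_j^e\quad(j=3,4),\qquad
A_j=\bigcup_eG_j^e\cup\bigcup_uB_j^u\quad(j=2,5,6).
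\]
By (B2) we have $B_2^u\subseteq A_3$, so these classes are nested. Every piece
of these unions contains $\varnothing$. We check the hypothesis of
Lemma~\ref{lem:union} at each level.

\smallskip\noindent\emph{Levels $5$ and $6$.}
The domains of two distinct pieces meet in a set $I$ that is empty, a port, or
a set $P_u\cup\{y_{u,e}\}$. By (B1), both pieces contain $2^I$. Hence the two
pieces meet in $2^I$, and so do their families of shattered sets.

\smallskip\noindent\emph{Levels $3$ and $4$.}
Let $J$ be a set of at least two edges. If they have no common end, then both
intersections in Lemma~\ref{lem:union} equal $\{\varnothing\}$. Otherwise let
$u$ be the common end, and let $w_J=\{w_{u,e}:e\in J\}$. By (B2),
\begin{align*}
\bigcap_{e\in J}G_j^e
 &=\{c\subseteq P_u: v_u\in c\text{ or }c\cap w_J=\varnothing\},\\
\bigcap_{e\in J}X(G_j^e)
 &=\{T\subseteq P_u: v_u\notin T\text{ or }T\cap w_J=\varnothing\}.
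\end{align*}
Indeed, the first sentence of (B2) gives both inclusions $\supseteq$. The
second gives both inclusions $\subseteq$, since it shows that $G^e_j$ does not
shatter $\{v_u,w_{u,e}\}$. Flipping $v_u$ is a bijection between the two
families.

\smallskip\noindent\emph{Level $2$.}
We use (B3). If $e,e',e''$ are the three edges at $u$, then $G_2^e$ and
$G_2^{e'}$ meet in $\{\varnothing,\{w_{u,e''}\}\}$, while $G_2^e$ and $B_2^u$
meet in $\{\varnothing,\{w_{u,e'}\},\{w_{u,e''}\}\}$. The remaining pairs of
pieces meet in $\{\varnothing\}$. In each case the families of shattered sets
have the same intersection as the pieces.

\smallskip
So $A_j$ is ample, and a set is shattered by $A_j$ if and only if it is
shattered by one of its pieces. In particular, $\vcdim(A_j)\le j$.

We turn to (i). By general position, the following sets are shattered:
\begin{itemize}
\item by $G_2$, every pair that avoids $E$;
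\item by $G_3$, every triple that meets $E$ in a subset of $\{2\}$ or of
$\{9\}$;
\item by $G_j$ for $j=5,6$, every $j$-set that meets $E$ in a subset of
$\{1,2\}$ or of $\{9,10\}$.
\end{itemize}
The other pairs inside nodes have the form $\{v_u,w_{u,e}\}$ and are shattered
by $B_2^u$. A node together with one of its proxies is shattered by $G_4$, by
the choice of $\eta$. The circuits of type (b) and their proper subsets are
shattered by $B_6^u$ and $B_5^u$, respectively. This proves (i).

Property (ii) is Lemma~\ref{lem:real}(ii) at the point $p_i$.

Finally, let $\pi$ be a circuit. The piece $G_5^e$ or $B_5^u$ whose domain
contains $\pi$ misses exactly one labeling of $\pi$. As $A_5$ does not shatter
$\pi$, this labeling is $g_\pi$. For type (b) it is the all-one labeling. For
types (a) and (c), its values in (iii) follow from Lemma~\ref{lem:real}(i) and
the signs of the coefficients in \eqref{eq:a} and \eqref{eq:c}.
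\end{proof}

\section{Unlabeled Compression of Size $d$}\label{s:size}

\begin{theorem}\label{thm:size}
For every $d\ge113$ there is an ample class $W$ of VC-dimension $d$, on
$d+3587$ points, that has no unlabeled sample compression scheme of size $d$,
proper or not. In particular, $W$ has no representation map.
\end{theorem}

We take a graded product of $37$ copies of the chain. A scheme of size $d$
will have to give the proxies the label $1$ in almost all copies. The circuits
of type (c) then make the nodes good, contrary to Lemma~\ref{lem:obs}.

\begin{proof}
Let $F(c)=\min\{j:c\in A_j\}$ be the grading on $U$ defined by
Proposition~\ref{prop:chain}, and let $f$ be its shattering function. Take
disjoint copies $U_1,\dots,U_{37}$ of $U$ and a further set $Z$ of $d-113$
points. Define
\[
W=\Bigl\{c:\ |c\cap Z|+\sum_{k=1}^{37}F(c\cap U_k)\le d\Bigr\}.
\]
By Lemma~\ref{lem:product}, $W$ is ample, and it shatters $S$ if and only if
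$|S\cap Z|+\sum_kf(S\cap U_k)\le d$. Since $\vcdim(A_j)\le j$, we have
$f(T)\ge|T|$ for all $T$. Hence $\vcdim(W)\le d$.

Call a set $Y$ \emph{tight} if $|Y|=d+1$, $Z\subseteq Y$, and each $Y\cap U_k$
is one of the sets listed in Proposition~\ref{prop:chain}(i). By that
property, $W$ shatters all proper subsets of a tight set $Y$. So $W|Y$ misses
exactly one labeling $g_Y$. Tight sets exist (take one circuit and $36$
nodes), and therefore $\vcdim(W)=d$.

Suppose that $\beta$ is the reconstructor of an unlabeled scheme of size $d$
for $W$. A \emph{frame} is the union of $Z$ and one node in each copy. A frame
has size $d-2$ and is shattered. An index $k$ is \emph{faulty} for a frame $S$
if $\beta(S)$ gives the label $0$ to some proxy of the node $S\cap U_k$.

\begin{claim}\label{cl:faulty}
At most two indices are faulty for any frame $S$.
\end{claim}

\begin{proof}
Suppose that $k_1,k_2,k_3$ are distinct faulty indices, as witnessed by the
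proxies $\zeta_1,\zeta_2,\zeta_3$. The set
$Y=S\cup\{\zeta_1,\zeta_2,\zeta_3\}$ is tight. The class $W$ contains the
product of $2^Z$, of $A_4$ in the copies $k_2,k_3$, and of $A_3$ in all other
copies. By Proposition~\ref{prop:chain}(i) and (ii), this product realizes
every labeling of $Y$ with label $1$ at $\zeta_1$. Hence $g_Y(\zeta_1)=0$, and
likewise $g_Y(\zeta_2)=g_Y(\zeta_3)=0$. So $\beta(S)$ agrees with $g_Y$ on
$Y\setminus S$, contrary to Lemma~\ref{lem:scheme}(ii).
\end{proof}

A \emph{fiber} is a pair $(k,L)$, where $L$ is the union of $Z$ and one node
in each copy other than $U_k$. There are $37\cdot36^{36}$ fibers. Each pair
consisting of a frame $S$ and an index $k$ belongs to exactly one fiber,
namely $(k,S\setminus U_k)$. By Claim~\ref{cl:faulty}, at most
$2\cdot36^{37}<2\cdot37\cdot36^{36}$ such pairs are faulty. Hence there is a
fiber $(k,L)$ such that $k$ is faulty for at most one of the $36$ frames
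$L\cup K$, where $K$ is a node of $U_k$.

Identify $U_k$ with $U$. For $T\in X(A_5)$ the set $L\cup T$ is shattered by
$W$, and we put
\[
\rho(T)=\beta(L\cup T)|U_k .
\]
Each set $\sigma_{i-1}\cup\sigma_i$ is a proper subset of a circuit, so it
lies in $X(A_5)$. Lemma~\ref{lem:scheme}(i), applied to
$L\cup\sigma_{i-1}\cup\sigma_i$, shows that $\rho$ satisfies (O1).

Now let $\pi$ be a circuit with core $T$. The set $Y=L\cup\pi$ is tight. The
class $W$ contains the product of $2^Z$, of $A_5$ in copy $k$, and of $A_3$ in
all other copies. Therefore $g_Y|\pi=g_\pi$. By Lemma~\ref{lem:scheme}(ii),
$\rho(T)$ disagrees with $g_\pi$ on $\pi\setminus T$. For types (a) and (b),
this is (O2). For type (c), it shows that a node $K_i$ is good whenever
$\rho(K_i)$ gives the label $1$ to both of its proxies. By the choice of the
fiber, at most one node is bad. This contradicts Lemma~\ref{lem:obs}.

The last assertion of the theorem follows from Theorem~\ref{thm:rep}.
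\end{proof}

\section{Proper Unlabeled Compression}\label{s:proper}

\begin{theorem}\label{thm:proper}
There is $\epsilon>0$ such that, for every sufficiently large multiple $n$ of
$100$, some ample class $W$ on $n$ points has the following property. Every
unlabeled sample compression scheme for $W$, of any size, outputs on some
sample a hypothesis at Hamming distance at least $\epsilon n$ from $W$. In
particular, $W$ has no proper unlabeled sample compression scheme.
\end{theorem}

Only the classes $A_3$ and $A_5$ are needed here. Let $F$ be the grading on
$U$ equal to $0$ on $A_3$, to $1$ on $A_5\setminus A_3$, and to $2$ elsewhere,
and let $f$ be its shattering function. Let $\mu$ be the probability measure
on $2^U$ with $\mu(T)$ proportional to $2^{-f(T)}$. Put
$m=\mathbb E_\mu f$ and $\delta=2^{-102}$. The proof rests on a quantitative
form of Corollary~\ref{cor:pair}.

\begin{lemma}\label{lem:gain}
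Every non-clashing map $\rho:2^U\to2^U$ satisfies
$\mathbb E_{T\sim\mu}F(\rho(T))\ge m+\delta$.
\end{lemma}

\begin{proof}
The map $\rho$ is injective, hence bijective. We have
\[
\mathbb E_{T\sim\mu}F(\rho(T))-m
=\sum_{A\in\{A_3,A_5\}}\bigl(\mu(X(A))-\mu(\rho^{-1}(A))\bigr).
\]
The families $X(A)$ and $\rho^{-1}(A)$ have the same size. Every set in $X(A)$
has $\mu$-mass larger by at least $\delta$ than every set outside $X(A)$. So
each summand is nonnegative, and it is at least $\delta$ unless
$\rho(X(A))=A$. If this equality held for both classes, then $\rho^{-1}$ would
restrict to a representation map of $A_5$ taking $A_3$ onto $X(A_3)$,
contrary to Corollary~\ref{cor:pair}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proper}]
Let $n=100N$, and take disjoint copies $U_1,\dots,U_N$ of $U$. Put
\[
\Lambda(c)=\sum_kF(c\cap U_k),\qquad t=N(m+\delta/4),\qquad
W=\{c:\Lambda(c)\le t\}.
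\]
By Lemma~\ref{lem:product}, $W$ is ample. Let $\beta$ be the reconstructor of
any unlabeled scheme for $W$. By Lemma~\ref{lem:scheme}(i), every $S\in X(W)$
is the compression of some sample. Put $h(S)=\beta(S)$ for such $S$, and
$h(S)=\varnothing$ for all other sets.

Choose $S$ at random, with independent parts $S\cap U_k$ of law $\mu$. Fix
$k$, and let $L=S\setminus U_k$. Consider the event
\[
\sum_{l\ne k}f(S\cap U_l)\le t-2 .
\]
It depends only on $L$. Its probability $\theta_N$ does not depend on $k$, and
$\theta_N\to1$ by the law of large numbers. On this event $L\cup U_k$ is
shattered, so by Lemma~\ref{lem:scheme}(i) the map
$T\mapsto h(L\cup T)|U_k$ is non-clashing on $2^{U_k}$. Conditioning on $L$
and applying Lemma~\ref{lem:gain}, we get
$\mathbb E\,F(h(S)\cap U_k)\ge\theta_N(m+\delta)$. Summing over $k$ gives, for
large $N$,
\[
\mathbb E\,\Lambda(h(S))\ge N(m+3\delta/4)=t+\delta N/2 .
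\]
Some $S$ therefore satisfies $\Lambda(h(S))\ge t+\delta N/2$. Since
$\Lambda(\varnothing)=0$, this $S$ is shattered, and $h(S)$ is an output of
the scheme. Changing one label changes $\Lambda$ by at most $2$. Hence $h(S)$
is at distance at least $\delta N/4$ from $W$, and we can take
$\epsilon=\delta/400$.
\end{proof}

\section{Representation Maps as Partitionings}\label{s:ball}

A pure simplicial complex is \emph{partitionable} if its faces can be split
into disjoint intervals, one for each facet, with that facet as top element.
For a class $C$ on $n$ points, let $\Sigma(C)$ be the complex whose faces are
the realizable samples of $C$, viewed as sets of pairs (point, label). It is a
subcomplex of the boundary of the $n$-dimensional cross-polytope, and its
facets are the concepts. The Cohen--Macaulay property of this complex was
studied by Yang~\cite{Yang}.

\begin{theorem}\label{thm:ball}
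There is a piecewise-linear (PL) simplicial ball that is not partitionable.
It can be chosen as a full-dimensional subcomplex of the boundary of a
cross-polytope.
\end{theorem}

This follows by applying the next proposition to a class from
Theorem~\ref{thm:size}.

\begin{proposition}
Let $C$ be a nonempty ample class on $n$ points, other than the full cube.
Then $\Sigma(C)$ is a PL ball of dimension $n-1$. It is partitionable if and
only if $C$ has a representation map.
\end{proposition}

\begin{proof}
We prove the first assertion by induction on $n$. For $n=1$ the complex is a
point. For $n>1$, fix a point $x$, and let $C_0,C_1$ be the ample classes on
the other points formed by the concepts with label $0$, respectively $1$, at
$x$. Each nonempty $C_b$ gives a PL ball or sphere $\Sigma(C_b)$. The cone
over it with apex $(x,b)$ is a PL ball that has $\Sigma(C_b)$ in its boundary,
and $\Sigma(C)$ is the union of these cones. If there is only one cone, we are
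done.

Otherwise the two cones meet in $\Sigma(C_0)\cap\Sigma(C_1)$. If a sample $s$
lies in this intersection, then the ample class of concepts of $C$ consistent
with $s$ shatters $\{x\}$, and so it contains an $\{x\}$-cube. Hence the
intersection is $\Sigma(C^x)$. The class $C^x$ is ample, nonempty (take $s$
empty), and not the full cube. By induction, $\Sigma(C^x)$ is a PL ball of
dimension $n-2$. Two PL balls of dimension $n-1$ that meet in a PL ball of
dimension $n-2$ lying in both boundaries have a PL ball as their
union~\cite[Chapter~3]{RS}.

A partitioning of $\Sigma(C)$ is a choice of a set $r(c)$ for each $c\in C$
such that the intervals from $c|r(c)$ to $c$ partition the realizable samples.
This is condition (1) of Theorem~\ref{thm:rep}. It remains to see that such an
$r$ is a bijection onto $X(C)$. Counting the samples with domain $Y$ gives
\[
|\{c:r(c)\subseteq Y\}|=\bigl|C|Y\bigr|=|X(C)\cap2^Y|
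\]
for every $Y$. By M\"obius inversion, $r$ takes each value in $X(C)$ exactly
once and takes no other value.
\end{proof}

\end{document}
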